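# On the number and the spectrum of closed geodesics on positively curved Finsler spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We show that a bumpy Finsler $n$-sphere, $n\ge3$, with reversibility $\lambda$ and flag curvature $(\frac{\lambda}{\lambda+1})^2<K\le1$ carries either exactly $2[\frac{n+1}2]$ or infinitely many prime closed geodesics. Without the bumpy assumption, if the number is finite, then after rescaling the critical modules of the energy agree at every level with those of a Katok metric. In particular, at least $2[\frac n2]$ prime closed geodesics have irrational average indices, and this bound is optimal.*

## 1. Introduction and main results

We study Finsler spheres with finitely many closed geodesics, and ask how far they can differ from the examples of Katok. We first fix the terminology.

**Definition 1.1.** *A Finsler metric is a function $F$ on the tangent bundle which is positively homogeneous of degree one, is smooth and positive off the zero section, and whose square has positive definite fibrewise Hessian there. Its reversibility is $\lambda=\max\{F(-y)\mid F(y)=1\}$.*

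A closed geodesic $c:S^1=\mathbb R/\mathbb Z\to S^n$ has iterates $c^m(s)=c(ms)$. It is *prime* if it is not an iterate of a shorter one. We identify closed geodesics that differ by a translation of the parameter. We write $L(c)$ for the length, $i(c)$ for the Morse index, $\hat i(c)=\lim i(c^m)/m$ for the average index, and $P_c$ for the linearized Poincaré map.

The metric is *bumpy* if $1$ is never an eigenvalue of $P_c$. We call $c$ *irrationally elliptic* if all eigenvalues of $P_c$ have modulus one and none is a root of unity. A prime $c$ is *visible* if the critical module $\overline C_*(c^m)$, recalled in Section 2, is non-zero for some $m$. For a bumpy metric every prime closed geodesic is visible.

Put $r=2[\frac{n+1}2]$. For $\omega\in[0,1)^{r/2}$, let $A_\omega$ be the vector field that rotates $r/2$ orthogonal planes of $\mathbb R^{n+1}$ with speeds $\omega_j$. The *Katok metric* $F_\omega$ has dual norm $|\eta|+\eta(A_\omega)$. Its flag curvature is $1$. For generic $\omega$ it has exactly $r$ prime closed geodesics, of lengths $2\pi/(1\pm\omega_j)$ ([Ka], [Zi2]).

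These examples led Anosov [An] to conjecture that every Finsler $n$-sphere has at least $r$ prime closed geodesics. They also raise the opposite question (cf. Long [Lo]): if the number is finite, must the closed geodesics look like Katok's? For $n=2$, Bangert and Long [BL] proved the lower bound, and Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu [CHHL] proved that the number is two or infinite.

For $n\ge3$, much of the work assumes Rademacher's pinching condition [Ra2]
$$\Big(\frac{\lambda}{\lambda+1}\Big)^2<K\le1.\tag{1.1}$$
Under (1.1) and finiteness, Wang [Wa1] found $[\frac n2]-2$ closed geodesics with irrational average indices, and $n-3$ in the bumpy case. He later proved Anosov's bound for bumpy metrics satisfying (1.1) [Wa2]. For degenerate metrics, Dong and Duan [DD] obtain $\frac n2+1$ closed geodesics when $n$ is even, and Duan and Xie [DX] obtain $n$ under a stronger pinching.

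The exact count was known when all closed geodesics are assumed irrationally elliptic [DL], or non-degenerate with indices of one parity (see [AM]). For dynamically convex hypersurfaces in $\mathbb R^{2n}$, Çineli, Ginzburg and Gürel [CGG1, CGG2] obtained upper bounds by comparing the filtered symplectic homology with that of an ellipsoid.

Our main results are as follows. Throughout, $n\ge3$.

**Theorem 1.2.** *A bumpy Finsler $n$-sphere satisfying (1.1) has either exactly $2[\frac{n+1}2]$ or infinitely many prime closed geodesics. In the first case, after rescaling, their lengths and the Morse indices of all their iterates are those of a Katok metric.*

**Theorem 1.3.** *Let $(S^n,F)$ satisfy (1.1) and have finitely many prime closed geodesics. After multiplying $F$ by a constant, there is a Katok metric $F_\omega$ with exactly $r$ prime closed geodesics such that, as graded vector spaces,*
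$$\bigoplus_{L_F(c)=t}\overline C_*(c)\ \cong\bigoplus_{L_{F_\omega}(c)=t}\overline C_*(c)\qquad\text{for every }t>0.$$

**Theorem 1.4.** *In the situation of Theorem 1.3 the following hold.*

*(i) If $n$ is even, there are exactly $n$ visible prime closed geodesics. If $n$ is odd, there are $n+1$ or $n$. In the last case, one of them has rational average index and a degenerate iterate.*

*(ii) At least $2[\frac n2]$ of them have irrational average indices.*

*(iii) If $1,\omega_1,\dots,\omega_{r/2}$ are rationally independent, all of them are irrationally elliptic.*

**Remark 1.5.** We use (1.1) only through its consequence $\hat i(c)>n-1$ for all closed geodesics ([Ra2] and [Ra3, Lemma 2]). The theorems hold under this weaker assumption. The bound in (ii) is attained by Katok metrics close to the round one; for odd $n$, take $\omega_1=0$ and the other speeds generic. We make no assertion about invisible closed geodesics. We also do not exclude the last case of (i), so Anosov's bound for degenerate metrics on odd-dimensional spheres is obtained only apart from that case.

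The idea of combining a Smith inequality with a bound on the lifetime of homology classes comes from Shelukhin [Sh] and [CGG1]. On loop spaces, a uniform lifetime bound and the comparison of a level with its double appear in the recent work [OAI], [CDZ] on Riemannian metrics. Here we use Rabinowitz loop homology to show that every sublevel set differs homologically from a truncation of the loop space by a single class. Tracking its degree gives arithmetic relations among the lengths, whose only solutions are Katok's.

We write $[x]$ for the integer part. We put $((x))=x-[x]-\frac12$ for $x\notin\mathbb Z$, and $((x))=0$ for $x\in\mathbb Z$. The letter $p$ denotes a prime number, $\mathbb F$ is $\mathbb Q$ or $\mathbb F_p$, and $d_k=k(n-1)$.

## 2. Critical point theory for closed geodesics

For the rest of the paper we assume:

**(F)** *There are finitely many prime closed geodesics $c_1,\dots,c_J$, and $\hat i(c_j)>n-1$ for all $j$.*

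Put $L_j=L(c_j)$ and $\mathcal L=\bigcup_jL_j\mathbb N$. On $\Lambda=H^1(S^1,S^n)$ let $E(\gamma)=\frac12\int F(\dot\gamma)^2$ and $\Lambda^t=\{E<t^2/2\}$. We write $t\pm$ for levels slightly above and below $t$. Rotation of loops induces an operator $\Delta$ of degree one on the homology of invariant pairs. Reduced homology $\tilde H$ is taken relative to a constant loop.

For a closed geodesic $c$ of length $t$, set
$$C_*(c)=H_*(\Lambda^t\cup S^1\!\cdot c,\Lambda^t),\qquad \overline C_*(c)=H_*\big((\Lambda^t\cup S^1\!\cdot c)/S^1,\Lambda^t/S^1;\mathbb Q\big).$$
With any coefficients, $C_*(t):=H_*(\Lambda^{t+},\Lambda^{t-})=\bigoplus_{L(c)=t}C_*(c)$. We recall the standard local theory ([GM], [Ra1], [BL]).

**Proposition 2.1.** *Let $c=c_j^m$.*

*(i) $C_*(c;\mathbb Z)$ is finitely generated, and $C_l(c)=0$ if $|l-\hat i(c)|>3n$.*

*(ii) $C_*(c)$ is the homology of $S^1\times_{\mathbb Z_m}(N,N^-)$ for a slice pair $(N,N^-)$. Hence there is an exact Wang sequence*
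$$0\to H_l(N,N^-)_{\mathbb Z_m}\xrightarrow{\iota}C_l(c)\xrightarrow{\partial}H_{l-1}(N,N^-)^{\mathbb Z_m}\to0,$$
*and $\partial\Delta\iota=\pm\sum_{g\in\mathbb Z_m}g$.*

*(iii) Let $M$ be an even common multiple of the orders of the roots of unity among the eigenvalues of all $P_{c_j}$. Then $C_{*+i(c)}(c;\mathbb F)$ depends only on $j$ and $\gcd(m,M)$.*

*(iv) If $c$ is non-degenerate, $\overline C_*(c)$ is $\mathbb Q$ in degree $i(c)$ when $i(c)-i(c_j)$ is even, and zero otherwise.*

By (ii), the Poincaré polynomial of $C_*(c;\mathbb F)$ is $(1+q)W(q)$, where $W$ has non-negative coefficients. Over $\mathbb Q$, the polynomial $W$ is that of $\overline C_*(c)$, and $\dim\overline C_l(c)$ is the rank of $\Delta$ on $C_l(c)$.

The map $\gamma\mapsto\gamma^p$ identifies $\Lambda^{t/p}$ with the fixed set of $\mathbb Z_p$ in $\Lambda^t$.

**Proposition 2.2.** *Let $(X,A)$ be a pair each of whose members is a constant loop or a regular sublevel set of some Finsler energy. Let $(X',A')$ be its $\mathbb Z_p$-fixed pair. Over $\mathbb F_p$, restriction $H^*_{\mathbb Z_p}(X,A)\to H^*(X',A')\otimes H^*(B\mathbb Z_p)$ is an isomorphism in high degrees, and*
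$$\dim H_*(X',A')\le\dim H_*(X,A)-2\operatorname{rank}\big(\Delta|_{H_*(X,A)}\big).\tag{2.1}$$
*Also $\dim C_*(c;\mathbb F_p)\le\dim C_*(c^p;\mathbb F_p)$.*

**Proof.** Geodesic polygons give finite-dimensional $\mathbb Z_p$-equivariant models of $X$ and $A$. The localization theorem [Bor] and the five lemma give the first assertion.

Compare the Borel spectral sequences of $\mathbb Z_p$ and $S^1$. The second differential is $\pm u\Delta^*$, where $u$ generates $H^2(B\mathbb Z_p)$. In each high total degree the third page therefore has dimension equal to the right side of (2.1). The last assertion follows in the same way after excision. ∎

**Proposition 2.3** ([Zi1], [CJY], [Me]). *The groups $\tilde H_*(\Lambda;\mathbb Z)$ vanish outside the degrees $d_k,d_k+1$, $k\ge1$. If $n$ or $k$ is odd, both groups are $\mathbb Z$, with generators $\alpha_k,\beta_k$ satisfying $\Delta\alpha_k=\pm k\beta_k$. If $n$ and $k$ are even, they are $\mathbb Z_2$ and $0$.*

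Put $\tau=1$ if $n$ is odd or $\mathbb F=\mathbb F_2$, and $\tau=2$ otherwise. Let $\mathcal K=\{1,1+\tau,1+2\tau,\dots\}$, and write $\mathcal K_0$ for this set when $\mathbb F=\mathbb Q$. Then $\tilde H_*(\Lambda;\mathbb F)$ has a basis of *pairs* $\alpha_k,\beta_k$, $k\in\mathcal K$, of degrees $d_k,d_k+1$.

The round energy is perfect [Zi1]. The reduced homology of its sublevel set $Y_j$ just above length $2\pi j$ maps isomorphically onto the span of the pairs $k\le2j$ and of $\beta_{2j+1}$.

Next let $V^t$, $t\in\mathbb R\cup\{\infty\}$, be the Rabinowitz Floer homology over $\mathbb F$ of the unit cotangent bundle of $F$, in action less than $t$. Put $V=V^\infty$. We need only the following properties ([CFO], [CO], [Ue], [CHO]; see [COS] for Finsler metrics).

**Proposition 2.4.** *(i) There are associative products $V^s_i\otimes V^t_j\to V^{s+t}_{i+j-n}$, compatible with increasing the levels, with unit in $V_n^{0+}$.*

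*(ii) For $t\in(0,\infty]\setminus\mathcal L$ there are natural exact sequences*
$$\cdots\to H^{-j}(\Lambda)\to H_j(\Lambda^t)\to V^t_j\to H^{1-j}(\Lambda)\to\cdots.$$
*For finite such $t$ we have $V_j^{-t}\cong H^{1-j}(\Lambda,\Lambda^t)$, compatibly with the maps to $H^{1-j}(\Lambda)$.*

*(iii) $V$ has a basis $\alpha_k,\beta_k$, $k\in1+\tau\mathbb Z$, of degrees $d_k,d_k+1$, extending the basis above. Every $\beta_k$ is invertible.*

In (iii), the invertibility of $\beta_3$ is Uebele's theorem. When $\tau=1$, the loop product $\beta_2^2$ is non-zero by the spectral sequence of [CJY]. We normalize the generators so that $\beta_k\beta_l=\beta_{k+l-1}$.

Let $a_k$ and $b_k$ be the infima of the levels $t$ for which $\alpha_k$, respectively $\beta_k$, comes from $V^t$.

**Lemma 2.5.** *(i) For $j\ge2$ we have $V^t_j=H_j(\Lambda^t)$ if $t>0$, and $V^t_j=0$ if $t<0$. The map $V^t\to V$ is injective for $0<t<\min\mathcal L$.*

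*(ii) We have $b_{k+l-1}\le b_k+b_l$. For $k\in\mathcal K$ we have $b_{-k}=-a_k$.*

*(iii) For $k\in\mathcal K$ we have $\max(a_k,b_k)\le\min(a_{k+\tau},b_{k+\tau})$. If $k\ne0$ in $\mathbb F$, then $b_k\le a_k$.*

**Proof.** The map $H_*(S^n)\to H_*(\Lambda)$ is injective, and bijective in degrees $\le1$. Thus Proposition 2.4(ii) gives (i), and shows that classes of degree $\le1$ have level $\le0$.

The inequality in (ii) comes from the product. The class $\beta_{-k}$ comes from $V^{-t}$ exactly when the generator of $H^{d_k}(\Lambda)$ vanishes on $\Lambda^t$. This gives $b_{-k}=-a_k$.

Multiplying by $\beta_{1-\tau}$ and $\alpha_{1-\tau}$ gives $a_k\le a_{k+\tau}$, $b_k\le b_{k+\tau}$ and $a_k\le b_{k+\tau}$. The operator $\Delta$ gives $b_k\le a_k$ when $k\ne0$ in $\mathbb F$. This applies to at least one of $k$ and $k+\tau$, so $b_k\le a_{k+\tau}$. ∎

**Theorem 2.6** (Hingston–Rademacher [HR]). *For each field $\mathbb F$ there is $\sigma>0$ such that $a_k-\sigma k$ and $b_k-\sigma k$ are bounded for $k\in\mathcal K$.*

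## 3. Iteration theory for sublevel sets

In this section $\mathbb F=\mathbb F_p$, and $F$ is rescaled so that $\sigma=1$. Put $\mathcal S=\mathcal L\cup\mathbb N$.

**Definition 3.1.** *Let $t>0$, $t\notin\mathcal S$. The pair $k\in\mathcal K$ is* started *at $t$ if $\min(a_k,b_k)<t$, and* complete *if $\max(a_k,b_k)<t$. Let $Q(t)$ count the started pairs and $P(t)$ the complete ones. Put*
$$\kappa(t)=\#\{k\in\mathcal K\mid k<t\},\qquad\phi(t)=\dim\ker\big(H_*(\Lambda^t)\to H_*(\Lambda)\big).$$

By Lemma 2.5(iii), both kinds of pairs form initial segments of $\mathcal K$, and $0\le Q-P\le1$. With $\psi=\phi+Q-P$, define
$$B=\phi+|P+Q-2\kappa|=\psi+2\max\{P-\kappa,\ \kappa-Q\}.\tag{3.1}$$
Let $P'$ and $Q'$ count only the pairs whose index is divisible by $p$.

**Lemma 3.2.** *If $s=pt\notin\mathcal S$, then*
$$\psi(t)+2P(t)\le\psi(s)+2P'(s),\qquad\psi(t)-2Q(t)\le\psi(s)-2Q'(s).\tag{3.2}$$
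*Moreover $B(t)\le B(s)$. If equality holds, then at level $s$ every pair $k<s$ with $p\nmid k$ is started, and no pair $k>s$ with $p\nmid k$ is complete.*

**Proof.** We have $\dim\tilde H_*(\Lambda^t)=\psi(t)+2P(t)$. The rank of $\Delta$ on $\tilde H_*(\Lambda^s)$ is at least $P(s)-P'(s)$. So (2.1) gives the first inequality.

For the second, take $j$ large and let $\kappa_j=\kappa(2j+)$. The fixed pair of $(Y_{pj},\Lambda^s)$ is $(Y_j,\Lambda^t)$, and
$$\dim H_*(Y_j,\Lambda^t)=\psi(t)-2Q(t)+2\kappa_j+1.$$
The analogous formula holds for $(Y_{pj},\Lambda^s)$. There the unstarted pairs of index prime to $p$ give
$$\operatorname{rank}\Delta\ge(\kappa_{pj}-Q(s))-(\kappa_j-Q'(s)).$$
Now apply (2.1) again.

Let $\mathcal E$ consist of the complete pairs $k>s$ and the unstarted pairs $k<s$ at level $s$. At most one kind occurs, and $B(s)=\psi(s)+2\#\mathcal E$. The number of multiples of $p$ in $\mathcal K$ below $s$ is $\kappa(t)$. Hence (3.1) and (3.2) give $B(t)\le\psi(s)+2\#(\mathcal E\cap p\mathbb Z)$, which proves the rest. ∎

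**Lemma 3.3.** *The function $B$ is bounded.*

**Proof.** By Theorem 2.6 it suffices to bound $\phi$. By the same theorem and Lemma 2.5(ii), there is $C_0$ such that for every even $T\ge0$ the classes $\beta_{1\pm T}$ have lifts $\theta_\pm\in V^{\pm T+C_0}$. By Proposition 2.1(i) we may also assume that $H_j(\Lambda^t)\to H_j(\Lambda)$ is bijective for $j\le2n-1$ and $t\ge C_0$. In particular $\theta_+\theta_-=1$ in $V^{2C_0}$.

Let $x\in H_j(\Lambda^t)$ vanish in $\Lambda$. If $j\ge2$, choose $T$ with $2\le j-d_T\le2n-1$. The class $\theta_-x\in V^{t-T+C_0}$ is zero if that level is negative, and in any case it vanishes in $V^{t-T+2C_0}$. Multiplying by $\theta_+$ shows that $x$ vanishes in $\Lambda^{t+3C_0}$. This is also true for $j\le1$.

Thus $\phi(t)\le\dim H_*(\Lambda^{t+3C_0},\Lambda^t)$, which is bounded by Proposition 2.1(iii). ∎

Call an even integer $T$ an *$\epsilon$-return time* if $\operatorname{dist}(T,L_j\mathbb Z)<\epsilon$ for all $j$.

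**Lemma 3.4.** *There are $\epsilon_0,T_0>0$, depending only on the rescaled metric, with the following property. Let $T>T_0$ be an $\epsilon$-return time with $\epsilon<\epsilon_0$. If $a_{T-1}\ge T-1$ and $b_{T+1}\le T+1$, then $b_{1\pm T}<\pm T+\epsilon$.*

**Proof.** By Lemma 2.5(iii), both $a_{T-1}$ and $b_{T+1}$ lie in $[T-1,T+1]$. Each is the length of some $c_j^m$ whose module $C_*$ is non-zero in the degree of the corresponding class. By Proposition 2.1(i), $m|\hat i(c_j)-(n-1)L_j|$ is bounded in terms of $n$.

For large $T$ this forces $\hat i(c_j)=(n-1)L_j$, so $L_j>1$ by (F). For small $\epsilon$, the only multiple of such an $L_j$ in $[T-1,T+1]$ is within $\epsilon$ of $T$. Finally, $b_{1-T}=-a_{T-1}$. ∎

**Proposition 3.5.** *We have $B\equiv1$. There are arbitrarily large even $T$ and levels $t\in(T,T+1)$ at which $\tilde H_*(\Lambda^t)$ maps isomorphically onto the span of the pairs $k\le T$ and of $\beta_{T+1}$. The constant $\sigma$ is the same over $\mathbb F_p$ and over $\mathbb Q$.*

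**Proof.** Let $I$ be an open interval on which $B$ takes its maximum. By Lemma 3.2, $B$ is maximal on $p^jI\setminus\mathcal S$ for all $j\ge1$. The equality case at the levels $k\pm$ then gives
$$b_k\le k\le a_k\qquad\text{for }k\in\mathcal K\cap p^jI,\ p\nmid k.$$

Fix $\epsilon<\epsilon_0$ with $5\epsilon<\min(1,\min\mathcal L)$. The $\epsilon$-return times divisible by $2p$ have bounded gaps. So there are arbitrarily large ones with $[T-1,T+1]\subset p^jI$ for some $j$. By Lemma 3.4, the classes $\beta_{1\pm T}$ have lifts $\theta_\pm\in V^{\pm T+\epsilon}$. By Lemma 2.5(i), $\theta_+\theta_-=1$ in $V^{2\epsilon}$.

Put $t=T+2\epsilon$, and let $x\in H_l(\Lambda^t)$ vanish in $\Lambda$. Since $t$ is large, we may assume $l\ge2$. Then $\theta_-x\in V^{3\epsilon}$ is zero by Lemma 2.5(i), so $x$ vanishes in $\Lambda^{T+4\epsilon}$. There is no critical level in $[t,T+4\epsilon]$, so $x=0$.

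Since $b_{T+1}<t<a_{T+1}$, the second assertion follows, and $B(t)=1$. As this is the maximum, $B\le1$ everywhere. Each $C_*(c)$ has Euler characteristic zero, so $\tilde H_*(\Lambda^s)$ has Euler characteristic $(-1)^n$ for every regular $s$. Hence $B$ is odd, and $B\equiv1$.

At the level $t$ above, $H_l(\Lambda,\Lambda^t)=0$ for $l<d_{T+1}$, and $H_l(\Lambda^t)=0$ for $l>d_{T+1}+1$. By universal coefficients the same holds over $\mathbb Q$. So the rational levels satisfy $a_{T-1}\le t\le a_{T+3}$, and $\sigma=1$ over $\mathbb Q$. ∎

From now on $\sigma=1$ for all fields. By (3.1), over every $\mathbb F_p$,
$$\psi\equiv1,\qquad P\le\kappa\le Q,\qquad b_k\le k\le a_k\quad(k\in\mathcal K,\ p\nmid k).\tag{3.3}$$

## 4. The critical modules

Let $S(\cdot)$ denote the reduced normalized singular chain complex over $\mathbb Z$, with its operator $\Delta$. Let $Z_k$ be the quotient of $S(\Lambda)$ by the chains of degree $>d_k+1$ and the boundaries of degree $d_k+1$. This is a complex of free groups, and it inherits $\Delta$. The complex $h_k=\ker(Z_k\to Z_{k-1})$ carries the homology of $\Lambda$ in degrees $d_k,d_k+1$. Put $h_t=0$ for $t\notin\mathbb N$.

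For $t\notin\mathcal S$, let $X_t$ be the fibre (the mapping cone shifted down by one) of $S(\Lambda^t)\to Z_{[t]}$. For any $t>0$, let $X_t'$ be the fibre of $S(\Lambda^{t+})\to Z_{[t-]}$. We have exact triangles compatible with $\Delta$:
$$X_{t+}\to X'_t\to h_t,\qquad X_{t-}\to X'_t\to S(\Lambda^{t+},\Lambda^{t-}).\tag{4.1}$$
Thus a complex computing $C_*(t)$ has a filtration whose successive quotients are $X_{t+}$, $h_t$ and $X_{t-}[1]$.

**Lemma 4.1.** *The homology $H_*(X_t;\mathbb Z)$ is a single copy of $\mathbb Z$, in a degree $D(t)\equiv n\pmod2$. Over any field, $\dim C_*(t)\le2$ for $t\notin\mathbb N$, and $\dim C_*(t)\le4$ for $t\in\mathbb N$.*

**Proof.** The image of $\tilde H_*(\Lambda^t;\mathbb F_p)$ either contains or is contained in the span of the pairs $k<t$. So $\dim H_*(X_t;\mathbb F_p)=B(t)=1$ for every $p$. The integral homology is finitely generated and has Euler characteristic $(-1)^n$, which gives the first assertion. The bounds follow from (4.1). ∎

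Let $W_t(q)$ be the Poincaré polynomial of $\bigoplus_{L(c)=t}\overline C_*(c)$. Put $w(t)=W_t(1)$ and $\mathcal N(t)=\sum_{s\le t}w(s)$. Let $\chi_t=1$ for $t\in\mathcal K_0$ and $\chi_t=0$ otherwise. Let $\kappa_0$ be the function $\kappa$ for $\mathcal K_0$.

**Proposition 4.2.** *All exponents of $W_t$ are congruent to $n-1$ modulo $2$, and*
$$W_t(q)=\chi_tq^{d_t}+\frac{q^{D(t+)+1}-q^{D(t-)+1}}{q^2-1}.\tag{4.2}$$
*Moreover*
$$w(t)\le1+\chi_t,\qquad D(t)=n+2\mathcal N(t)-2\kappa_0(t).\tag{4.3}$$

**Proof.** Work over $\mathbb Q$ and let $l\equiv n\pmod2$. The kernels of $\tilde H_*(\Lambda^{t\pm})\to\tilde H_*(\Lambda)$ come from $X_{t\pm}$, so they have the parity of $n$. Hence $\tilde H_l(\Lambda^{t+})\to C_l(t)$ is onto. Since $\Delta$ vanishes on $\tilde H_l(\Lambda)$, it also vanishes on $\tilde H_l(\Lambda^{t+})$, and therefore on $C_l(t)$. So $\overline C_l(c)=0$ for all $c$.

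In the filtration given by (4.1), generators can cancel only in pairs whose lower degree has the parity of $n$. Let $U(q)$ record these lower degrees. Separating the two parities in $(1+q)W_t$ gives
$$qW_t=q^{D(t+)}+\chi_tq^{d_t+1}-U,\qquad W_t=q^{D(t-)+1}+\chi_tq^{d_t}-qU.$$
These imply the bound on $w$, and eliminating $U$ gives (4.2). Setting $q=1$ and using $D(0+)=n$ gives the formula for $D$. ∎

**Lemma 4.3.** *If $C_*(c_j^m;\mathbb F)\ne0$ for some $m$ and $\mathbb F$, then $\hat i(c_j)=(n-1)L_j$ and $L_j>1$. Moreover*
$$\mathcal N(t)=\sum_{0<\xi<1}e_\xi\,[t\xi]\tag{4.4}$$
*with finitely many non-zero integers $e_\xi$, and $e_\xi\ge0$ for $\xi\ge\frac12$.*

**Proof.** By Proposition 2.1(iii) and Möbius inversion,
$$\dim\overline C_*(c_j^m)=\sum_{l\mid\gcd(m,M)}e_{j,l}$$
with integers $e_{j,l}$ and $e_{j,1}\ge0$. This expresses $\mathcal N$ as a finite sum of the form (4.4), over the numbers $\xi=1/(lL_j)$.

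By (4.3), $D$ is therefore a linear function plus a bounded one. At the levels of Proposition 3.5 we have $D(t)=d_{T+1}+1$. Hence $D(t)=(n-1)t+O(1)$, and $C_*(t;\mathbb F)$ lies in degrees $(n-1)t+O(1)$.

If $C_*(c_j^m;\mathbb F)\neq0$ for one $m$, this holds for infinitely many. Proposition 2.1(i) gives $\hat i(c_j)=(n-1)L_j$, so $L_j>1$. Thus all $\xi$ that occur are less than $1$, and those with $l\ge2$ are less than $\frac12$. ∎

**Lemma 4.4.** *Over $\mathbb Q$, every $k\in\mathcal K_0$ satisfies either $b_k<k<a_k$ or $b_k=k=a_k$.*

**Proof.** Whether $\alpha_k$ or $\beta_k$ comes from $\Lambda^{k\pm}$ is the same over $\mathbb Q$ as over $\mathbb F_p$ for large $p$. So we may work over such a field, and $b_k\le k\le a_k$. For $k=1$ both inequalities are strict by Lemma 4.3.

Let $k\ge2$, and let $\epsilon<\epsilon_0$ be smaller than the distance from $k$ to $\mathcal S\setminus\{k\}$. For any finitely many real numbers $x_j$, there are infinitely many primes $p$ for which all $(p+1)x_j$ are as close to integers as we wish [KM]. So we can choose a large $p$ for which $T=(p+1)k$ is an $\epsilon$-return time. As $p\nmid T\pm1$, Lemma 3.4 and (3.3) give $b_{1\pm T}<\pm T+\epsilon$.

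If $b_k=k$, the pair $k$ is unstarted at $k-$. By (3.2) with $\psi=1$, the pair $pk$ is unstarted at $pk-$. Thus
$$pk\le b_{pk}\le b_{-k}+b_{1+T}<-a_k+T+\epsilon,$$
which forces $a_k=k$.

If $a_k=k$, the pair $k$ is complete at $k+$, so the pair $pk$ is complete at $pk+$. Thus
$$-pk\le-a_{pk}=b_{-pk}\le b_k+b_{1-T}<b_k-T+\epsilon,$$
which forces $b_k=k$. ∎

For $k\in\mathbb N$, define
$$\delta(k)=\tfrac12\big(D(k-)+D(k+)\big)-d_k\in\mathbb Z,\qquad g(k)=\sum_\xi e_\xi((k\xi)).$$

**Proposition 4.5.** *We have $\sum e_\xi=r$ and $\delta=-2g$. Moreover $g(k)=0$ for all $k\in\mathcal K_0$.*

**Proof.** Let $k\in\mathcal K_0$ and $d=d_k$. We first show that $\delta(k)=0$. If $b_k<k<a_k$, then $\beta_k$ gives $D(k-)=d+1$ and $\alpha_k$ gives $D(k+)=d-1$, as required.

Suppose $b_k=k=a_k$. The coefficient of $q^d$ in $W_k$ is then $1$ or $2$. If it is $2$, then $W_k=2q^d$, and (4.2) gives $D(k\pm)=d\pm1$.

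Suppose it is $1$, so that $C_d(k)$ and $C_{d+1}(k)$ have rank one. The connecting map $H_*(Z_k;\mathbb Z)\to H_{*-1}(X_{k+};\mathbb Z)$ vanishes rationally, hence vanishes. So $\alpha_k,\beta_k$ lift to integral classes on $\Lambda^{k+}$. Their images $\bar\alpha,\bar\beta\in C_*(k;\mathbb Z)$ remain non-zero in $H_*(\Lambda,\Lambda^{k-};\mathbb Q)$. Therefore $\Delta\bar\alpha=\pm k\bar\beta$ modulo torsion.

Since $H_d(X_{k+})=0$, the lift of $\alpha_k$ gives a generator of $H_d(X_k')$. The cokernel of $H_d(X'_k)\to C_d(k)$ is finite and embeds in the free group $H_{d-1}(X_{k-})$. So $\bar\alpha$ generates $C_d(k;\mathbb Z)$. Modulo torsion, we conclude that $\Delta C_d(k)\subset kC_{d+1}(k)$.

Let $c_j^m$ be the closed geodesic of length $k$ with $\overline C_d\ne0$. Since $\overline C_{d+1}=0$, Proposition 2.1(ii) gives $mC_{d+1}(k)\subset\Delta C_d(k)$ modulo torsion. Hence $k\mid m$ and $L_j=k/m\le1$, contrary to Lemma 4.3. So $\delta=0$ on $\mathcal K_0$.

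By (4.3) and (4.4), for all $k\in\mathbb N$,
$$\delta(k)=\mathcal N(k-)+\mathcal N(k+)-r(k-1)=k\Big(2\sum e_\xi\xi-r\Big)+\Big(r-\sum e_\xi\Big)-2g(k).$$
The function $g$ is bounded and has mean zero over the odd integers, where $\delta$ vanishes. So both brackets vanish. ∎

## 5. Even levels on even-dimensional spheres

For odd $n$ we now know that $g\equiv0$. In this section $n\ge4$ is even, and we reach the same conclusion using coefficients in $\mathbb F_2$.

Let $\mathcal H$ denote $S^1$-equivariant cohomology, a module over $\mathbb F_2[u]$, and put $\mathcal H(t)=\mathcal H(\Lambda^{t+},\Lambda^{t-})$. By the Leray–Hirsch theorem, $H^*_{\mathbb Z_2}=\mathcal H\oplus v\mathcal H$ with $v^2=u$. Let $\rho$ be restriction to the $\mathbb Z_2$-fixed set. Proposition 2.2 gives
$$\operatorname{rank}_{\mathbb F_2[u]}\mathcal H(t)=\dim C^*(t/2).\tag{5.1}$$

Equivariant cohomology is computed from cochains by adjoining $u$ and adding $u\Delta^*$ to the differential [Jo]. Apply the homological perturbation lemma to the filtration from (4.1). It shows that $\mathcal H(t)$ is the cohomology of a free $\mathbb F_2[u]$-module on generators
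$$\mathbf x,\ \mathbf a,\ \mathbf b,\ \mathbf z\quad\text{of degrees}\quad D(t-)+1,\ d_t,\ d_t+1,\ D(t+),$$
where $\mathbf a,\mathbf b$ occur only for $t\in\mathbb N$. The submodules $\langle\mathbf x\rangle$ and $\langle\mathbf x,\mathbf a,\mathbf b\rangle$ are subcomplexes. Setting $u=0$ computes $C^*(t)$.

On $\langle\mathbf a,\mathbf b\rangle$ the induced differential is $\mathbf b\mapsto u\mathbf a$ for odd $t$, and zero for even $t$, by Proposition 2.3. In all cases the differential is therefore a square matrix from the even generators to the odd ones. By (4.2), its determinant is $0$ or $u^{w(t)}$. For even $t$ it reads
$$\mathrm d\mathbf a=y_1\mathbf x,\quad\mathrm d\mathbf z=y_2\mathbf b+y_3\mathbf x,\qquad\deg y_1=d_t-D(t-),\quad\deg y_2=D(t+)-d_t.\tag{5.2}$$

Call $t$ *inessential* if $C^*(t;\mathbb F_2)=0$.

**Lemma 5.1.** *Let $t/2$ be inessential. If $w(t)=0$, then $t$ is inessential. If $t$ is an even integer, then $|\delta(t)|=w(t)$.*

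**Proof.** By (5.1) the determinant is non-zero. If $w(t)=0$ it is a unit, which proves the first assertion. For even $t$ we get $y_1y_2\ne0$, so $D(t-)\le d_t\le D(t+)$. These three numbers are even, and $D(t+)-D(t-)=2w(t)\le2$. ∎

**Lemma 5.2.** *Let $m$ be odd and inessential, with $\delta(2m)=-1$. Put $k=4m$ and $d=d_k$. At level $k$ we have $y_1=0$, $y_2\neq0$, $D(k+)\ge d$ and $D(k-)\le d+2$. If $D(k-)=d+2$, then $Sq^2\mathbf b=\mathbf x$ in $C^*(k)$.*

**Proof.** Put $d'=d/2$, so $d'\equiv2\pmod4$. At level $2m$ we have $D(2m-)=d'-2$, $y_1=u$ and $y_2=1$. So $C^*(2m)$ has a basis $\mathbf x',\mathbf a'$ of degrees $d'-1,d'$, with $\Delta^*\mathbf a'=\mathbf x'$. Since $H^{d'-1}(Z_{2m-1})=0$, the class $\mathbf x'$ spans the image of the coboundary from $\Lambda^{2m-}$.

The equivariant coboundary from $\Lambda^{k-}$ has image in $\mathbb F_2[u]\mathbf x$. By localization, $\mathbf x$ is not torsion and $\rho(\mathbf x)\in\mathbb F_2[v]\mathbf x'$. By (5.1), the matrix (5.2) has rank one. Hence $y_1=0$ and $y_2\ne0$, so $D(k+)\ge d$. Also $\mathbf a$ and $\mathbf x$ are independent over $\mathbb F_2[v]$.

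Now assume $D(k-)\ge d+2$. Let $\Pi=(\Lambda,\Lambda^{k-})$, with fixed pair $\Pi'=(\Lambda,\Lambda^{2m-})$. The chain complex of $\Pi$ is equivalent to the cone of a map $X_{k-}\to\ker(S(\Lambda)\to Z_{k-1})$, and similarly for $\Pi'$. No pair of index $\ge k$ is started at $k-$. Hence, in degrees $\le d+3$, the space $H^*(\Pi)$ has the following basis:

- $\mathbf a$ and $\mathbf b=Sq^1\mathbf a$;
- $\mathbf x$, if $D(k-)=d+2$;
- if $n=4$, a class $\mathbf c\in\operatorname{im}\Delta^*$ that maps to the generator of $H^{d+3}(\Lambda)$.

The classes $\mathbf a,\mathbf b,\mathbf x$ restrict to the local classes of the same names. Lift $\mathbf a$ to $\mathcal H^d(\Pi)$, and lift $\mathbf b$ as $Sq^1\mathbf a$. By the Gysin sequence, $\mathbf c$ has a lift killed by $u$, and hence by $\rho$.

In degrees $\le d'+2$, the space $H^*(\Pi')$ has basis $\mathbf x',\mathbf a',\mathbf b'=Sq^1\mathbf a'$. The class $\mathbf x'$ spans the kernel of the map to $H^*(\Lambda)$, so its positive Steenrod squares vanish. We compute modulo $H^{>d'+2}(\Pi')[v]$, and write
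$$\rho(\mathbf a)=s_1v^{d'+1}\mathbf x'+s_2v^{d'}\mathbf a'+s_3v^{d'-1}\mathbf b'.$$
The local independence of $\mathbf a$ and $\mathbf x$ gives $s_2=1$.

To find $s_1$, note that $C^*(2m;\mathbb Z_{(2)})$ is free of rank two, with $\Delta^*\mathbf a'$ an odd multiple of $\mathbf x'$. On the fixed set the circle acts with double speed. So the Borel differential of the local fixed pair sends $\mathbf a'$ to $2u\mathbf x'$, up to a unit. Its $S^1$-equivariant cohomology over $\mathbb Z_{(2)}$ therefore vanishes in even degrees and has no element of order four. Thus $Sq^1$ is injective in even degrees modulo $2$. On this pair $Sq^1\rho(\mathbf a)=s_1v^{d'+2}\mathbf x'$, so $s_1=1$.

The Cartan formula gives $\rho(Sq^2\mathbf a)=v^{d'+3}\mathbf x'+v^{d'+2}\mathbf a'$. Since $\mathcal H^{d+2}(\Pi)$ is spanned by $u\mathbf a$, we get $s_3=0$. Consequently
$$\rho(\mathbf b)=v^{d'+2}\mathbf x'+v^{d'}\mathbf b',\qquad\rho(Sq^2\mathbf b)=v^{d'+2}\mathbf b'.$$
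So $Sq^2\mathbf b$ is not in the span of $u\mathbf b$ and $\mathbf c$. By the Gysin sequence, its image in $H^{d+3}(\Pi)$ is not a multiple of $\mathbf c$. Hence $D(k-)=d+2$, and this image is $\mathbf x$ or $\mathbf x+\mathbf c$. On the based loop space $\mathbf b$ and $\mathbf x$ vanish while $\mathbf c$ does not. Thus the image is $\mathbf x$. ∎

**Proposition 5.3.** *We have $g(k)=0$ for all $k\in\mathbb N$.*

**Proof.** Split $g=g_0+g_1$ into the sums over rational and irrational $\xi$. Enlarge $M$ so that it is divisible by the numerators of all rational $L_j$, and so that all $\xi$ with $e_\xi\neq0$ lie in
$$\tfrac1M\mathbb Z\oplus\mathbb Z\vartheta_1\oplus\dots\oplus\mathbb Z\vartheta_s,$$
where $1,\vartheta_1,\dots,\vartheta_s$ are rationally independent. For fixed $j$, as $m$ runs through a residue class modulo $M$, the function $g_0(jm)$ is constant and $g_1(jm)$ has mean zero. So $g_0$ and $g_1$ both vanish on odd integers.

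Put $r_0=\sum_{\xi\in\mathbb Q}e_\xi=w(M)\in\{0,1\}$. From $g_0(1)=0$ we get $\sum_{\xi\in\mathbb Q}e_\xi\xi=r_0/2$.

Suppose $r_0=0$. On rational levels, $w$ is non-negative and periodic, and its sum over a period is zero. So it vanishes there. Starting from small levels, Lemma 5.1 shows that every rational level is inessential, and then that $\delta(k)=0$ for even $k$.

It remains to exclude $r_0=1$. In that case the rational terms of $\mathcal N(k-)+\mathcal N(k+)$ sum to $k-1-2g_0(k)$. Therefore
$$2g_0(k)\in1+w(k)+2\mathbb Z\qquad\text{for even }k.\tag{5.3}$$
From now on $m$ is prime to $M$. For $j=1,2,4$, the closed geodesics of length $jm$ are the $m$-th iterates of those of length $j$, and they have the same modules up to shift. In particular $m$ is inessential, by Lemma 4.3.

**Claim 1.** *We have $\delta(2m)=-2g_1(2m)=\pm1$.*

If $w(2)=0$, Lemma 5.1 gives $\delta(2m)=0$ for all $m$. Averaging gives $g_0(2)=0$, contrary to (5.3). So $w(2m)=1$ and $\delta(2m)=\pm1$. Its mean over a residue class is $-2g_0(2m)$, which is even by (5.3) and hence zero.

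**Claim 2.** *There is an odd integer $\nu$ such that $g_1(4m)=\nu g_1(2m)$ outside a set of density zero.*

By Kronecker's theorem, each $m$ has a partner $m'\equiv-m\pmod M$ with $\delta(jm')=-\delta(jm)$ for $j=2,4$.

Suppose $w(4)=0$. If $\delta(2m)=-1$, Lemma 5.2 gives $\delta(4m)\in\{0,2\}$. Using partners, we get $\delta(4m)+\delta(2m)=\pm1$ for all $m$. Its mean over each residue class is odd by (5.3). So it equals that mean for almost all $m$, and we can take $\nu=-1$.

Suppose $w(4)=1$. It suffices to show that the odd number $\delta(4m)$ is the same for all $m$ with $\delta(2m)=-1$. Indeed, partners then give $\delta(4m)=\nu\delta(2m)$, and we subtract the means.

For such $m$, Lemma 5.2 gives $\delta(4m)\in\{-1,1,3\}$. The value $-1$ occurs exactly when $\dim C^*(4m)=2$, and this dimension does not depend on $m$. Otherwise $C^*(4m)$ has generators in degrees
$$d,\quad d+1,\quad d+\delta(4m),\quad d+\delta(4m)+1,\qquad d=d_{4m}.$$
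If one closed geodesic contributes all four, its graded module up to shift determines $\delta(4m)$. If two contribute, each occupies two consecutive degrees. Then $\delta(4m)=3$ is impossible, because by Lemma 5.2 the operation $Sq^2$ would map one summand non-trivially to the other. This proves Claim 2.

We now derive a contradiction. Write each irrational $\xi$ as $r_\xi+\langle\mathbf n_\xi,\vartheta\rangle$ with $r_\xi\in\frac1M\mathbb Z$ and $\mathbf n_\xi\in\mathbb Z^s$. Choose $\mathbf v\in\mathbb Z^s$ such that all $n_\xi=\langle\mathbf n_\xi,\mathbf v\rangle$ are non-zero. For $m_0$ prime to $M$, put
$$G_j(y)=\sum_{\xi\notin\mathbb Q}e_\xi\big(\big(j(m_0r_\xi+n_\xi y)\big)\big).$$
The points $m\vartheta$, $m\equiv m_0\pmod M$, are equidistributed in the torus. Hence, outside a finite subset of $\mathbb R/\mathbb Z$,
$$G_1=0,\qquad|G_2|=\tfrac12,\qquad G_4=\nu G_2.$$
Changing the signs of $e_\xi,r_\xi,n_\xi$ together, we may assume $n_\xi>0$. Put
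$$x_\xi=\exp(2\pi i\,m_0r_\xi)\,z^{n_\xi},\qquad\Phi_j(z)=\prod_{\xi\notin\mathbb Q}(1-x_\xi^j)^{e_\xi}.$$
The function $\operatorname{Im}\log\Phi_j$ is bounded and harmonic in the unit disc, with boundary values $\pi G_j$. Therefore $\Phi_1=1$, $\Phi_4=\Phi_2^\nu$, $\Phi_2\not\equiv1$ and $\operatorname{Re}\Phi_2\ge0$.

By Carathéodory's lemma, the Taylor coefficients of $\Phi_2$ have modulus at most $2$. They are cyclotomic integers. Varying $m_0$ shows that all their Galois conjugates obey the same bound.

Let $f=\sum e_\xi x_\xi/(1-x_\xi)$. As power series modulo $4$,
$$\Phi_2=\Phi_2/\Phi_1^2\equiv1+2f,\qquad\Phi_2^{\nu-2}=\Phi_4/\Phi_2^2\equiv1+2f^2.$$
Since $\nu$ is odd, $f(1-f)\equiv0\pmod2$. As $1-f$ is invertible, $\Phi_2\equiv1\pmod4$. But a non-zero algebraic integer divisible by $4$ has a conjugate of modulus at least $4$. So $\Phi_2$ is identically $1$, a contradiction. ∎

## 6. Proof of the main theorems

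By Remark 1.5, we may assume (F).

**Proof of Theorem 1.3.** By Propositions 4.5 and 5.3, $\sum e_\xi((k\xi))=0$ for all $k\in\mathbb N$. Davenport's identity [Da] states that, with $\mu$ the Möbius function,
$$\sum_{m\ge1}\frac{\mu(m)}m((mx))=-\frac1\pi\sin2\pi x\qquad\text{for all real }x.$$
It gives $\sum e_\xi\sin2\pi k\xi=0$ for all $k$. By the independence of characters, $e_\xi=e_{1-\xi}$.

By Lemma 4.3, all $e_\xi$ are then non-negative, and their sum $r$ is even. Listing the $\xi$ with multiplicity, we obtain $\xi_1,\dots,\xi_r\in(0,1)$ that form $r/2$ pairs $\{\xi,1-\xi\}$, with
$$w(t)=\#\{j\mid t\xi_j\in\mathbb Z\}.\tag{6.1}$$
By (4.3), the irrational $\xi_j$ are pairwise incommensurable. Evaluating at a suitable even integer shows that there is at most one rational pair, and none if $n$ is even.

For each pair take the speed $|2\xi-1|$, and let $F_\omega$ be the resulting Katok metric. Its geodesics are great circles carried along by the rotation [Zi2]. Their component in the $j$-th plane has frequencies $1\pm\omega_j$, and for even $n$ the remaining coordinate has frequency $1$. The frequencies occurring in a closed geodesic are commensurable, so it lies in a single plane. Thus $F_\omega$ has exactly $r$ prime closed geodesics, of lengths $\pi/\xi_j$.

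The Poincaré map of a circle of length $L$ in the $j$-th plane consists of rotations by $(1\pm\omega_l)L$, $l\ne j$, and also by $L$ if $n$ is even. These angles are irrational multiples of $\pi$. So all closed geodesics of $F_\omega$ are non-degenerate and elliptic, and their critical modules have dimension one.

The metric $F_\omega/\pi$ has $\hat i=(n-1)L$. It therefore satisfies (F), with $\sigma=1$ by Lemma 4.3, and it has the same function $\mathcal N$ as $F$. By (4.2) and (4.3), $\mathcal N$ determines every $W_t$. ∎

**Proof of Theorem 1.4.** We first show that
$$\overline C_*(\gamma)\ne0\quad\Longrightarrow\quad\overline C_*(\gamma^m)\ne0\ \text{ for all }m.\tag{6.2}$$
It suffices to treat $m=p$. Put $t=pL(\gamma)$. By (6.1), $w(t)\ge1$, and $w(t)=2$ if $t$ is an integer. So $\dim C_*(t;\mathbb Q)$ attains the bound of Lemma 4.1. Hence each closed geodesic of length $t$ has modules of the same dimension over $\mathbb Q$ and $\mathbb F_p$. Proposition 2.2 gives $C_*(\gamma^p;\mathbb F_p)\ne0$, which proves (6.2).

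By (6.2), visible prime closed geodesics with commensurable lengths have iterates of one common length with non-zero critical modules. By (6.1), each irrational $\xi_j$ therefore corresponds to exactly one visible prime closed geodesic. A rational pair corresponds to one or two. If it corresponds to one, some iterate has a critical module of dimension two and is degenerate. Since $\hat i=(n-1)L$ for visible geodesics, this proves (i) and (ii).

For (iii), let $\gamma$ have length $1/\xi_1$ and $\overline C_*(\gamma)\ne0$. Let $m\in M\mathbb N$ and $t=m/\xi_1$. By Proposition 2.1(iii) and (4.2), the difference $i(\gamma^m)-D(t+)$ is constant.

Given a small $\eta\ne0$, Kronecker's theorem gives $m$ such that $t$ is very close to $\eta$ modulo $2$, and $t\xi_j$ is very close to $\eta/2$ modulo $1$ for both members of every other pair. By (4.3), $D(t+)-(n-1)t$ is then near $n$ if $\eta>0$, and near $2-n$ if $\eta<0$. So $i(\gamma^m)-m\hat i(\gamma)$ has oscillation at least $2(n-1)$.

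On the other hand, Bott's formula [Bot] gives
$$i(\gamma^m)-m\hat i(\gamma)=\text{const}+2\sum_\vartheta J_\vartheta((m\vartheta)).$$
Here $\vartheta\in(0,\frac12)$ is irrational, and $|J_\vartheta|$ is at most the multiplicity of $\exp(2\pi i\vartheta)$ as an eigenvalue of $P_\gamma$. These multiplicities must therefore sum to $n-1$. So $\gamma$ and its underlying prime closed geodesic are irrationally elliptic. The same argument applies to each $\xi_j$. ∎

**Proof of Theorem 1.2.** Suppose the number of prime closed geodesics is finite. By Proposition 2.1(iv) and (6.2), every $\overline C_*(c_j^m)$ is $\mathbb Q$ in degree $i(c_j^m)$. Hence
$$\sum_{j=1}^J[t/L_j]=\mathcal N(t)=\sum_{j=1}^r[t\xi_j].$$
Comparing the first jumps successively gives $J=r$ and, after reordering, $L_j=1/\xi_j$. Each non-zero $W_t$ has a single exponent: if $w(t)=2$, then $W_t=2q^{d_t}$ by (4.2) and $\delta(t)=0$. So the Morse indices of corresponding iterates agree by Theorem 1.3. ∎
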